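# The monotone depth of reachability is ½ log² n + log n · log log n + O(log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the depth of monotone fan-in 2 circuits for $s$–$t$ reachability, directed or undirected, up to an additive $O(\log n)$. We do so for every bound on the length of the path. The optimal circuits can be built in polynomial time. This sharpens Volkov's non-constructive upper bound $(\frac12+o(1))\log^2 n$, improves his constructive constant from $7/8$ to $1/2$, and shows that $1/2$ is optimal. We also prove that the smallest monotone switching networks for directed reachability have size $n^{(1/2+o(1))\log n}$, answering a question of Potechin.

## 1. Previous results and new results

Throughout, $\log=\log_2$, and circuits use AND and OR gates of fan-in 2. The input is the adjacency matrix $(e_{uv})$ of a directed graph on $n$ vertices, two of which are $s$ and $t$.

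For $1\le \ell<n$, let $D(n,\ell)$ be the least depth of a circuit that outputs 1 when there is an $s$–$t$ path with at most $\ell$ edges, and 0 when there is no $s$–$t$ path. Reachability is the case $\ell=n-1$. Define $D_{\rm u}(n,\ell)$ in the same way for undirected graphs. Identifying $e_{uv}$ with $e_{vu}$ shows that $D_{\rm u}\le D$.

**Known upper bounds.** Repeated squaring gives depth $(1+o(1))\log^2 n$. The best bound I know of is Volkov's [1]:
$$D(n,\ell)\le \log n\log \ell-\tfrac12\log^2\ell+o(\log^2 n).$$
His proof is non-constructive, and its error term works out to $O(\log^{3/2}n\,\log\log n)$. His explicit circuits for reachability have depth $(\frac78+o(1))\log^2n$.

**Known lower bounds.** Karchmer and Wigderson [2] proved that depth $\Omega(\log^2 n)$ is necessary, even for undirected graphs. The best explicitly stated constant I know of is $1/16$. It comes from Potechin [4], who showed that the smallest monotone switching network for directed reachability has size between $n^{(1/16-o(1))\log n}$ and $n^{(1+o(1))\log n}$. He asked for the exact constant in the exponent.

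Other proofs use the fork game [3] or lifting theorems (see [5]). These work with graphs having $\ell$ layers of width $n/\ell$, so they cannot give a constant above $1/4$. Indeed, on such graphs divide and conquer has depth $\log\ell\,\log(n/\ell)+O(\log n)$.

**New results.** Put
$$M(n,\ell)=\log n\log\ell-\tfrac12\log^2\ell+\log\ell\,\log\log n .$$
All implied constants below are absolute.

**Theorem 1.** For $1\le\ell<n$, we have $D(n,\ell)\le M(n,\ell)+O(\log n)$. Circuits of this depth and of size $O(n^5\log n)$ can be constructed deterministically in time polynomial in $n$.

**Theorem 2.** For $1\le\ell<n$, we have $D_{\rm u}(n,\ell)\ge M(n,\ell)-O(\log n)$.

In particular, directed and undirected reachability both have monotone depth
$$\tfrac12\log^2 n+\log n\,\log\log n+O(\log n).$$

**Theorem 3.** The least number $N$ of nodes in a monotone switching network for directed reachability satisfies
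$$\log N=\tfrac12\log^2 n+O(\log n\log\log n).$$
The same holds for the least size of a monotone formula.

**Outline.** To split a path of length $g$, a circuit can look for a vertex in a central window of about $g/\log n$ vertices. A pseudorandom list of about $(n/g)\log n$ candidates contains such a vertex. Summing the logarithms of the list sizes over all halvings gives $M(n,\ell)$. The lower bound shows that every circuit pays this price, up to $O(1)$ per halving on average.

**Credit for ideas.** Hitting windows of a path with a sparse set is Volkov's idea. Combining pairwise independence with expander walks is a standard sampling device [14]. Lemma 4 follows the removal of error sets in [8]. Lemma 5 is a sunflower-type count in the tradition of [9, 10]. The adversary in Section 4 is inspired by the lifting arguments of [6, 7]. Section 5 uses a pebbling invariant as in [4, 13], and a count from the East model of statistical physics [11]. An expression analogous to $M$ governs the relaxation time of that model [12].

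We may assume that $n$ is large. We write $k=\lceil\log n\rceil$.

## 2. The construction: proof of Theorem 1

Take a prime $p\in[n,2n]$ and regard the vertex set as a subset of $\mathbb F_p$. A *seed* is an element of $\mathbb F_p^2$.

**An expander on the seeds.** The Margulis–Gabber–Galil graph is an explicit 8-regular multigraph on $\mathbb F_p^2$. Its nontrivial eigenvalues have absolute value at most $5\sqrt2$ [15, §8]. Let $\Gamma$ be its 12th power. Then $\Gamma$ has constant degree, and its normalized nontrivial eigenvalues have absolute value below $1/4$.

By the expander mixing lemma, if two sets have no edge of $\Gamma$ between them, the product of their densities is at most $1/16$. Hence:

**(E)** If $F$ contains at least half of the seeds, then at least $7/8$ of the seeds have a neighbour in $F$.

**Lengths.** Put
$$L_0=1,\qquad \omega_i=\lfloor L_{i-1}/k\rfloor+1,\qquad L_i=2L_{i-1}-\omega_i+1 .$$
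For $i\le k+2$ we have
$$2^i\ge L_i\ge(2-1/k)^i\ge 2^i\bigl(1-\tfrac{i}{2k}\bigr)\ge 2^{i-2}.$$
Let $m$ be least with $L_m\ge\ell$. Then $\log\ell\le m\le\lceil\log\ell\rceil+2$. Also $2^{i-3}/k\le\omega_i\le n$ for $1\le i\le m$.

**Candidate lists.** Let $z=(\alpha,\beta)$ be a seed. If $\omega_i\le4$, put $H_i(z)=\mathbb F_p$. Otherwise put
$$H_i(z)=\{\alpha+\beta j:\ 0\le j<\lceil 4p/\omega_i\rceil\}.$$
In both cases $|H_i(z)|=O(n/\omega_i)$, and the following holds.

**(H)** If $|U|\ge\omega_i$, then $H_i(z)$ meets $U$ for at least $3/4$ of the seeds.

This is trivial in the first case. In the second, the points $\alpha+\beta j$ are uniform and pairwise independent for a random seed. The number of them in $U$ has mean at least 4 and variance at most its mean, so Chebyshev's inequality applies.

**The circuit.** For distinct vertices $u,v$ and a seed $z$, define
$$C_0(u,v,z)=e_{uv},\qquad C_i^+(u,v,z)=\bigvee_{z'\in\Gamma(z)}C_i(u,v,z'),$$
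$$C_i(u,v,z)=C^+_{i-1}(u,v,z)\ \vee\bigvee_{x\in H_i(z)}\bigl(C^+_{i-1}(u,x,z)\wedge C^+_{i-1}(x,v,z)\bigr).$$
Here $x$ ranges only over vertices other than $u$ and $v$. The output is $\bigvee_z C_m(s,t,z)$.

By induction, $C_i(u,v,z)=1$ implies that $v$ is reachable from $u$. The next claim gives the other half of correctness.

**Claim.** Let $P$ be a simple path in the input graph with at most $L_i$ edges. There is a set $F$ containing at least half of the seeds such that $C_i(u,v,z)=1$ whenever $z\in F$ and $u$ precedes $v$ on $P$.

*Proof.* For $i=0$ take all seeds. Let $i\ge1$. If $P$ has at most $L_{i-1}$ edges, use the induction hypothesis, (E), and the first term of $C_i$.

Otherwise, let $P'$ and $P''$ be the prefix and suffix of $P$ with $L_{i-1}$ edges. Let $F'$ and $F''$ be their sets of seeds. The two subpaths share a set $U$ of at least $2L_{i-1}-L_i+1=\omega_i$ vertices.

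Let $F$ consist of the seeds $z$ that have a neighbour in $F'$, have a neighbour in $F''$, and satisfy $H_i(z)\cap U\ne\emptyset$. By (E) and (H), its density is at least $1-\frac18-\frac18-\frac14=\frac12$.

Let $z\in F$. If $u$ and $v$ both lie on $P'$, or both lie on $P''$, the first term of $C_i(u,v,z)$ is 1. Otherwise $u$ precedes $U$ and $v$ follows it. Then the term of any $x\in H_i(z)\cap U$ is 1. ∎

Implement each large OR as a balanced tree. Level $i$ adds depth
$$\log(n/\omega_i)+O(1)\le\log n-i+\log\log n+O(1),$$
and the final OR adds $O(\log n)$. Since $m=\log\ell+O(1)$, the total depth is at most $M(n,\ell)+O(\log n)$. The size is $O(n^4)+\sum_i O(n^5/\omega_i)=O(n^5\log n)$, and all wiring is explicit. This proves Theorem 1. ∎

## 3. Three lemmas on sets of cuts

Let $V$ be the set of the $n-2$ vertices other than $s$ and $t$. A *cut* is a colouring $y\in\{0,1\}^V$, extended by $y_s=1$ and $y_t=0$. The *density* of a set $B$ of cuts is $|B|/2^{|V|}$.

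A *pattern* $\sigma$ is a colouring of a subset of $V$, and $|\sigma|$ is the size of that subset. Write $B[\sigma]$ for the set of cuts in $B$ that extend $\sigma$. We say that $B$ *forbids* $\sigma$ if $B[\sigma]=\emptyset$.

Fix the polylogarithmic parameters
$$r=k^2+2,\qquad b=k^4,\qquad K=16b^8 .$$
Call $B$ *regular* if, whenever $|\sigma|\le2r$, the set $B[\sigma]$ is empty or has density at least $2^{-b}$.

**Lemma 4.** Given at most $2^{k^2+1}$ sets of cuts $B_w$, there is a set $Y$ such that every $B_w\cap Y$ is regular and $Y$ forbids no pattern of size at most $2r$.

*Proof.* Start with all cuts in $Y$. While some $(B_w\cap Y)[\sigma]$ with $|\sigma|\le 2r$ is nonempty and has density below $2^{-b}$, delete it from $Y$.

Each pair $(w,\sigma)$ is used at most once, and there are at most $2^{k^2+1}(2n)^{2r}=2^{O(k^3)}$ pairs. The deleted set therefore has density at most $2^{O(k^3)-k^4}<2^{-2r}$. It cannot contain all extensions of a pattern of size at most $2r$. ∎

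For nonempty $B$ and $T\subseteq V$, put $\widehat B(T)=\mathbb E_{y\in B}\prod_{v\in T}(-1)^{y_v}$. The hypercontractive inequality [16, Ch. 9] states that $\sum_T\eta^{|T|}\hat f(T)^2\le\|f\|_{1+\eta}^2$ for real functions $f$ on the cube and $0\le\eta\le1$.

Suppose $B$ has density $\delta\ge2^{-b}$. Taking $f=1_B/\delta$ and $\eta=1/b$ gives
$$\sum_T b^{-|T|}\,\widehat B(T)^2\le\delta^{-2/(b+1)}\le4. \tag{1}$$

Suppose $B[\sigma]\neq\emptyset$. An *obstruction* for $(B,\sigma)$ is an inclusion-minimal pattern $\tau$, on vertices not coloured by $\sigma$, such that $B$ forbids $\sigma\cup\tau$. Obstructions are nonempty.

**Lemma 5.** If $B$ is regular, $B[\sigma]\ne\emptyset$ and $|\sigma|+j\le2r$, then $(B,\sigma)$ has at most $K^j$ obstructions of size $j$.

*Proof.* Suppose the family $\mathcal F$ of these obstructions has more than $K^j$ members. Choose an inclusion-maximal pattern $\gamma$ that is contained in at least $K^{-|\gamma|}|\mathcal F|$ members. The empty pattern has this property and no pattern of size $j$ does, so $|\gamma|<j$.

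Since obstructions are minimal, $B'=B[\sigma\cup\gamma]$ is nonempty. By regularity, (1) applies to it.

Pick a uniformly random member of $\mathcal F$ containing $\gamma$, and remove $\gamma$ from it. Call the result $\tau$. Let $p_T$ be the probability that $\tau$ colours every vertex of $T$. By maximality of $\gamma$, each colouring of $T$ is contained in $\tau$ with probability at most $K^{-|T|}$. Hence $p_T\le(2/K)^{|T|}$.

Since $B'$ forbids $\tau$,
$$0=\mathbb E_{y\in B'}\prod_{v\in\operatorname{dom}\tau}\bigl(1+(-1)^{y_v+\tau_v}\bigr)=1+\sum_{\emptyset\ne T\subseteq\operatorname{dom}\tau}\pm\widehat{B'}(T).$$
Average over $\tau$, and apply Cauchy–Schwarz and (1):
$$1\le\sum_{T\ne\emptyset}p_T|\widehat{B'}(T)|\le2\Bigl(\sum_{T\neq\emptyset}p_T^2\,b^{|T|}\Bigr)^{1/2}.$$
The last sum is at most
$$\sum_{T\ne\emptyset}p_T(2b/K)^{|T|}=(1+2b/K)^{j-|\gamma|}-1\le e^{4br/K}-1<\tfrac14 ,$$
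a contradiction. ∎

For obstructions of size one we cannot afford the factor $K$. The next lemma removes it outside a small exceptional set.

**Lemma 6.** Every $B$ of density at least $2^{-b}$ has a set $Z(B)$ of at most $K$ vertices with the following property. If $B'\subseteq B$ has density at least $2^{-b}$ and $|B'|\ge2^{-j}|B|$, then at most $2\cdot2^{j/2}$ vertices of $V\setminus Z(B)$ have constant colour on $B'$.

*Proof.* Let $Z(B)$ be the union of all $T$ with $1\le|T|\le4$ and $|\widehat B(T)|\ge b^{-2}$. By (1) there are at most $4b^8$ such sets, so $|Z(B)|\le K$.

Suppose $m$ vertices $v\in V\setminus Z(B)$ have constant colours $c_v$ on $B'$. The density of $B'$ forces $m\le b$. Let $X(y)=\sum_v(-1)^{y_v+c_v}$, summed over these vertices. Then $X=m$ on $B'$.

In the expansion of $X^4$, at most $3m^2$ terms are identically 1. Every other term has mean at most $b^{-2}$ on $B$. Therefore
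$$2^{-j}m^4\le\mathbb E_{y\in B}X^4\le3m^2+m^4b^{-2}\le4m^2 ,$$
which gives $m\le 2\cdot2^{j/2}$. ∎

## 4. The lower bound: proof of Theorem 2

Until the last paragraph of this section, assume that $\ell\le\varepsilon n$, where $\varepsilon=K^{-20}$.

### 4.1 A potential function

For real $0<g\le\ell$, define
$$\theta(g)=\log\frac ng,\qquad W(g)=1+\frac g{\theta(g)},\qquad R(g)=\frac{2^{-11}n}{W(g)},$$
$$\phi(g)=\exp\Bigl(-\int_1^g\log R(u)\,\frac{du}u\Bigr).$$
The function $R$ is decreasing. For $1\le g\le\ell$ we have $W(g)\le2g$ and $\theta(g)\ge20\log K$. It follows that
$$\theta(g)/2\le\log R(g)\le k,\qquad R(g)\le\theta(g)\,n/g\le(n/g)^{1.1}. \tag{2}$$
Thus $\phi$ is decreasing, $\phi(1)=1$, and $\phi\ge2^{-k^2}$.

For an integer $m\ge1$ we have $\theta(g/m)\le m\theta(g)$. This gives $W(g/m)\ge W(g)/m^2$, and so
$$\phi(g/m)\le R(g/m)^{\log m}\phi(g)\le\bigl(m^2R(g)\bigr)^{\log m}\phi(g). \tag{3}$$

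A *gap* is an interval $[a,a+g]\subseteq[0,\ell]$ with integer endpoints and length $g\ge1$. A sequence of positions $\mathbf i\in\{1,\dots,\ell-1\}^j$ cuts the gap at those of its entries that lie in the interior of the gap. Let $g(\mathbf i)$ be the length of the longest resulting piece.

**Lemma 7.** For every gap of length $g\ge2$,
$$\frac{41}n\sum_{i=1}^{\ell-1}\phi(g(i))+\sum_{j\ge2}\Bigl(\frac{8K}n\Bigr)^j\sum_{\mathbf i\in\{1,\dots,\ell-1\}^j}\phi(g(\mathbf i))\ \le\ \phi(g).$$

*Proof.* Write $\theta,W,R$ for the values at $g$. We bound three contributions.

*One position, in the interior.* Here $g(i)=g/2+\xi$, where $\xi$ is the distance from $i$ to the centre of the gap. By (2), the integrand defining $\phi$ is at least $\theta/(2g)$ on $[g/2,g]$. So $\phi(g(i))\le\phi(g/2)e^{-\xi\theta/(2g)}$. The sum over interior positions is at most
$$2\phi(g/2)\sum_{\xi=0}^\infty e^{-\xi\theta/(2g)}\le2\Bigl(1+\frac{2g}\theta\Bigr)\phi(g/2)\le4W\cdot4R\,\phi(g)=\frac{n}{128}\phi(g),$$
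where we used (3) with $m=2$. The contribution is at most $\frac{41}{128}\phi(g)$.

*One position, not in the interior.* The contribution is at most $41\varepsilon\,\phi(g)=o(\phi(g))$.

*Sequences of $j\ge2$ positions.* At most $\binom jm g^m\ell^{j-m}$ sequences have exactly $m$ entries in the interior. Each of them has $g(\mathbf i)\ge g/(m+1)$.

Since $\ln(1+m)\le\sqrt m$, we have $(m+1)^{2\log(m+1)}\le32^m$. Put $\rho=g/n\le\varepsilon$. Then (3) gives
$$n^{-j}\sum_{\mathbf i}\frac{\phi(g(\mathbf i))}{\phi(g)}\le\sum_{m=0}^j\binom jm32^m\cdot\varepsilon^{j-m}\rho^mR^{\log(m+1)} .$$
In every term, $\varepsilon^{j-m}\rho^mR^{\log(m+1)}\le k\varepsilon^{j/10}$:

- For $m=0$ this is clear.
- For $m=1$, use $\rho R\le\theta\le k$ and $j-1\ge j/10$.
- For $m\ge2$, we have $\log(m+1)\le0.8m$. So (2) gives $\rho^mR^{\log(m+1)}\le\rho^{0.12m}\le\varepsilon^{m/10}$.

The contribution of all $j\ge2$ is therefore at most
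$$k\sum_{j\ge2}(8K\cdot64\cdot\varepsilon^{1/10})^j\,\phi(g)=k\sum_{j\ge2}(512/K)^j\,\phi(g)=o(\phi(g)).$$
For large $n$, the three contributions sum to less than $\phi(g)$. ∎

### 4.2 Rectangles and states

Take a circuit of depth $D$ for the undirected problem. We will prove that
$$D\ge\log(1/\phi(\ell))-1. \tag{4}$$
Since $\phi\ge2^{-k^2}$, we may assume $D\le k^2$.

From now on, a *path* is a sequence $x=(x_0=s,x_1,\dots,x_{\ell-1},x_\ell=t)$ of distinct vertices. The circuit accepts the graph formed by any path. For every cut, it rejects the graph consisting of all monochromatic edges.

Unfold the circuit into a tree, and put $h(w)=D-\operatorname{depth}(w)\ge0$ for each node $w$. Following [2], assign to $w$ a set $A_w$ of paths that it accepts and a set $B_w$ of cuts that it rejects:

- The root gets all paths and all cuts.
- An OR node partitions $A_w$ between its children and passes $B_w$ to both.
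- An AND node partitions $B_w$ between its children and passes $A_w$ to both.

Consider a leaf $w$ with both sets nonempty. Its variable is an edge that lies on every path in $A_w$ and is bichromatic under every cut in $B_w$.

Apply Lemma 4 and replace each $B_w$ by $B_w\cap Y$. The root now has the set $Y$, the other properties persist, and every $B_w$ is regular.

A *state* $S$ consists of a gap $[a,a+g]$ and $q\le r$ *pins*. A pin is a requirement $x_i=v$, with $1\le i<\ell$ and $v\in V$. The pins have distinct positions and distinct vertices, and no pinned position lies in the interior of the gap.

The pattern $\sigma_S$ gives a pinned vertex colour 1 if its position is at most $a$, and colour 0 if its position is at least $a+g$. Let $\mu_S$ be the uniform distribution on paths satisfying the pins. The *free* vertices of such a path are its unpinned vertices in $V$.

Let $x$ be a path satisfying the pins.

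- It is **alive** at $(w,S)$ if $x\in A_w$ and $B_w[\sigma_S\cup\tau]\ne\emptyset$ for every pattern $\tau$ on at most $r-q$ free vertices of $x$. This includes the empty pattern.
- It is **clean** at $(w,S)$ if it is alive there and, in addition, either $q=r$ or none of its free vertices lies in $Z(B_w[\sigma_S])$.

To *extend* $S$ by a list of $j\le r-q$ new pins, add the pins, cut the gap at their positions, and keep the leftmost longest piece. Call the result $S'$. The old pins keep their colours, so $\sigma_{S'}$ extends $\sigma_S$. The definition of being alive then gives:

**(A)** If $x$ is alive at $(w,S)$ and satisfies the new pins, then $x$ is alive at $(w,S')$.

### 4.3 The main estimate

**Proposition 8.** For every node $w$ and every state $S$ with $q$ pins and gap length $g$,
$$\mu_S\{x:\ x\text{ is clean at }(w,S)\}\le2^{h(w)+q}\phi(g).$$

*Proof.* We use downward induction on $q$, for all nodes and states at once. If $q\ge r-1$ or $g=1$, the right side is at least 1. So assume $q\le r-2$ and $g\ge2$. Write $\sigma=\sigma_S$. We may also assume $B_w[\sigma]\ne\emptyset$, since otherwise no path is alive.

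**Step 1: no path is alive at a leaf in state $S$.** Suppose $x$ is alive at a leaf. The leaf's variable is then an edge $\{x_i,x_{i+1}\}$.

Among $s$, $t$ and the pinned vertices, colour 1 occurs only at positions at most $a$. Colour 0 occurs only at positions at least $a+2$. So we can colour the free ends of the edge to make it monochromatic. Since $r-q\ge2$, some cut of the leaf extends this colouring. This contradicts the leaf property.

**Step 2: a subtree.** At each AND node $u$ in the subtree of $w$, let $u^+$ be a child that receives at least half of $B_u[\sigma]$. Starting from $w$, keep both children of each OR node, and keep only $u^+$ at each AND node $u$. Call the resulting tree $\mathcal T$.

For an AND node $u$ of $\mathcal T$, let $d(u)$ be the number of AND nodes of $\mathcal T$ strictly above it. Then
$$|B_{u^+}[\sigma]|\ge2^{-d(u)-1}|B_w[\sigma]|>0 . \tag{5}$$
Moreover, for every $d\ge 0$,
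$$\sum_{u:\,d(u)=d}2^{h(u)}\le2^{h(w)-d}. \tag{6}$$
To see (6), walk down $\mathcal T$, tossing a fair coin at each OR node. The walk visits $u$ with probability $2^{h(u)-h(w)+d(u)}$. It visits at most one AND node with $d(u)=d$.

**Step 3: each clean path is clean in a state with more pins.** Let $x$ be clean at $(w,S)$. Follow $x$ down $\mathcal T$, taking at each OR node the child that receives $x$. Such a move keeps $x$ alive. By Step 1, there is an AND node $u$ such that $x$ is alive at $(u,S)$ but not at $(u^+,S)$.

By (5), $B_{u^+}[\sigma]$ is nonempty. Hence some obstruction $\tau$ for $(B_{u^+},\sigma)$, with $|\tau|\le r-q$, lies on free vertices of $x$. Start a list of new pins by pinning the vertices of $\tau$ at their positions in $x$. List them according to a fixed ordering of $V$.

Now repeat the following. Let $S'$ be the extension of the original state $S$ by the current list. By (A), $x$ is alive at $(u,S')$. If it is clean there, stop. Otherwise $S'$ has fewer than $r$ pins, and $x$ has a free vertex in $Z(B_u[\sigma_{S'}])$. Append to the list the pin of the first such vertex.

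The process ends with a list of $j\ge1$ pins such that $x$ is clean at $(u,S')$.

**Step 4: counting the lists.** Fix $u$ and the sequence $\mathbf i$ of the $j$ positions in the final list. We count the possible sequences of vertices, over all clean paths $x$.

Suppose $j=1$. The one vertex carries an obstruction of size one, so its colour is constant on $B_{u^+}[\sigma]$. It lies outside $Z(B_w[\sigma])$, because $x$ is clean at $(w,S)$. By regularity, (5) and Lemma 6, there are at most $2\cdot2^{(d(u)+1)/2}\le3\cdot2^{d(u)/2}$ possibilities.

Suppose $j\ge2$. There are at most $j$ choices for $|\tau|$, and then at most $K^{|\tau|}$ choices for $\tau$ by Lemma 5. Each later vertex lies in a set of size at most $K$ that is determined by $u$ and the earlier pins. So there are at most $jK^j$ possibilities.

**Step 5: summing.** A path drawn from $\mu_S$ satisfies $j$ given new pins with probability at most $(n-2-r)^{-j}\le(2/n)^j$. Conditioned on this, it has distribution $\mu_{S'}$. By induction, it is then clean at $(u,S')$ with probability at most $2^{h(u)+q+j}\phi(g(\mathbf i))$.

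By Steps 3 and 4, the probability in the proposition is at most
$$\sum_u2^{h(u)+q}\Bigl[\frac{12\cdot2^{d(u)/2}}n\sum_i\phi(g(i))+\sum_{j\ge2}j\Bigl(\frac{4K}n\Bigr)^j\sum_{\mathbf i}\phi(g(\mathbf i))\Bigr].$$
Group the nodes $u$ by $d(u)$ and apply (6). We have $12\sum_{d\ge0}2^{-d/2}<41$ and $j\sum_{d\ge0}2^{-d}\le2^j$. The sum is therefore at most $2^{h(w)+q}$ times the left side of the inequality in Lemma 7. That lemma completes the induction. ∎

### 4.4 Completing the proof

Apply Proposition 8 at the root, with no pins and the gap $[0,\ell]$. Every path is alive, because $Y$ forbids no pattern of size at most $r$. A random path meets $Z(Y)$ with probability at most $K\ell/(n-2)\le\frac12$. Thus $\frac12\le2^D\phi(\ell)$, which is (4).

Put $\kappa=\log n$ and $\lambda=\log\ell$. Then $\log(1/\phi(\ell))=\int_0^\lambda\log R(2^u)\,du$, and
$$\log R(2^u)\ge(\kappa-u)+\log\kappa+\log(1-u/\kappa)-11-\log(1+\kappa2^{-u}).$$
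The first two terms integrate to $M(n,\ell)$. The remaining terms lose only $O(\kappa)$, because
$$\int_0^\kappa\log(1-u/\kappa)\,du=-\kappa\log e,\qquad\int_0^\infty\log(1+\kappa2^{-u})\,du=O(\log^2\kappa).$$
This proves Theorem 2 for $\ell\le\ell_0:=\lfloor\varepsilon n\rfloor$.

For $\ell_0<\ell<n$, use $D_{\rm u}(n,\ell)\ge D_{\rm u}(n,\ell_0)$. Since $\log(n/\ell_0)=O(\log\kappa)$, we have $M(n,\ell)-M(n,\ell_0)=O(\log^2\kappa)$. This proves Theorem 2 in full. ∎

## 5. Switching networks: proof of Theorem 3

A *monotone switching network* is an undirected multigraph with a source node and a sink node, whose edges are labelled by input variables. It accepts an input if the edges with true labels connect the source to the sink.

A monotone formula with $L$ leaves gives a series–parallel network with at most $L+1$ nodes. Thus Theorem 1 gives both upper bounds, and it suffices to prove the lower bound for networks.

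We use the following result. Let $\mathcal E_m$ be the family of sets of positive integers that can be reached from $\emptyset$ without ever having more than $m$ elements. A move inserts or deletes $i+1$, and is allowed if $i=0$ or $i$ is in the set.

**Fact (Chung, Diaconis and Graham [11]).** Every member of $\mathcal E_m$ is contained in $\{1,\dots,2^m-1\}$. For large $m$, $|\mathcal E_m|\le m!\,2^{\binom m2}$.

Put $m=\lfloor\log(n/(32K))\rfloor$ and $\ell=2^m$, so that $8K\ell/n\le1/4$. Take a network for directed reachability with $N$ nodes. We may assume $N\le2^{k^2}$.

For a cut $y$, let $G_y$ contain every arc except those from colour 1 to colour 0. For a network node $w$, let $B_w$ be the set of cuts $y$ such that $w$ is connected to the source on input $G_y$. Apply Lemma 4 and replace each $B_w$ by $B_w\cap Y$. Now the source has the set $Y$ and the sink has the empty set.

**Decision trees.** Fix a path $x$ of length $\ell$. For each node $w$ we define a decision tree on $z\in\{0,1\}^{\ell-1}$, where $z_i$ is read as the colour of $x_i$. Put $z_0=1$ and $z_\ell=0$. With $\sigma$ the pattern of answers so far, the tree applies the first rule that fits:

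1. If $|\sigma|>r-2$, abort.
2. If $B_w$ forbids $\sigma$, output 0.
3. If some obstruction for $(B_w,\sigma)$ of size at most $r$ lies on vertices of $x$, query all vertices of the first such obstruction, and repeat.
4. Otherwise output 1.

Every branch queries at most $2r$ vertices. If it queries exactly $j$, its set of queried vertices belongs to a family of at most $(4K)^j$ sets that depends on $w$ but **not on $x$**. Indeed, there are at most $2^j$ choices for the sizes of the rounds. By Lemma 5, a round of size $j'$ has at most $K^{j'}$ possible obstructions, each with $2^{j'}$ possible answers.

Now let $x$ be uniformly random. The probability that some tree has an aborting branch is at most
$$N\sum_{j\ge r-1}(4K)^j(2\ell/n)^j\le2^{k^2}\sum_{j\ge r-1}4^{-j}<\tfrac12 .$$
Call $x$ *good* if no tree has an aborting branch.

**Lemma 9.** If $x$ is good, then some branch of some tree queries all positions of some $I\in\mathcal E_m$ with $|I|=m$.

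*Proof.* Let $f_w$ be the function computed by the tree of $w$. If $f_w(z)=0$, then $z$ contains a pattern of size at most $r-2$ forbidden by $B_w$. If $f_w(z)=1$, then $z$ contains no pattern of size at most $r$ forbidden by $B_w$, since otherwise rule 3 would still apply. In particular, $f_{\rm source}=1$ and $f_{\rm sink}=0$.

Suppose a network edge $ww'$ is labelled by the arc $x_i\to x_{i+1}$, and suppose $(z_i,z_{i+1})\ne(1,0)$. If $f_w(z)=0$, take a pattern in $z$ of size at most $r-2$ forbidden by $B_w$. Add to it the colours of those of $x_i,x_{i+1}$ that lie in $V$.

For every cut $y$ extending the resulting pattern, the arc is present in $G_y$. So $B_w$ and $B_{w'}$ agree on these cuts, and $B_{w'}$ also forbids the pattern. Hence $f_{w'}(z)=0$. By symmetry, $f_w(z)=f_{w'}(z)$ unless $(z_i,z_{i+1})=(1,0)$.

Writing $z_T=\prod_{j\in T}z_j$, we therefore have an identity of real multilinear polynomials
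$$f_w-f_{w'}=z_i(1-z_{i+1})\sum_{T\subseteq\{1,\dots,\ell-1\}\setminus\{i,i+1\}}c_T\,z_T. \tag{7}$$

Define a linear functional $\Lambda$ by $\Lambda(z_T)=1[T\in\mathcal E_m]$. Then $\Lambda(f_{\rm source})=1$ and $\Lambda(f_{\rm sink})=0$. The network accepts the graph of $x$, so some edge $ww'$ as above has $\Lambda(f_w-f_{w'})\ne0$.

For $T$ in (7), put $I=T\cup\{i\}$, or $I=T$ if $i=0$. Then $c_T$ is the coefficient of $z_I$ in $f_w-f_{w'}$. The term of $T$ contributes
$$c_T\bigl(1[I\in\mathcal E_m]-1[I\cup\{i+1\}\in\mathcal E_m]\bigr)$$
to $\Lambda(f_w-f_{w'})$. This also holds when $i+1=\ell$, because no member of $\mathcal E_m$ contains $\ell$.

The sets $I$ and $I\cup\{i+1\}$ differ by one move. So the difference of indicators is nonzero only if $I\in\mathcal E_m$ and $|I|=m$. For some such $I$, then, the monomial $z_I$ occurs in $f_w$ or in $f_{w'}$. A monomial can occur in the polynomial of a decision tree only if some branch queries all of its variables. ∎

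Fix $w$ and a set $I$ of $m$ positions. A given set of $j\le 2r$ vertices lies on a random path and covers the positions $I$ with probability at most $j^m\ell^{j-m}(2/n)^j$. So the probability that the tree of $w$ has a branch querying all of $I$ is at most
$$\sum_{j=m}^{2r}(4K)^j(2r)^m\ell^{j-m}(2/n)^j\le2\,(16Kr/n)^m .$$

At least half of the paths are good. Lemma 9, the Fact and a union bound give
$$\tfrac12\le N\cdot m!\,2^{\binom m2}\cdot2\,(16Kr/n)^m .$$
Since $m=\log n-O(\log\log n)$, we conclude that
$$\log N\ge m\log n-\tfrac12m^2-O(m\log\log n)=\tfrac12\log^2n-O(\log n\log\log n).$$
This proves Theorem 3. ∎
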